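# Holonomic D-modules and non-abelian Hodge theory in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in large characteristic $p$, the Azumaya algebra of crystalline differential operators splits on a closed subscheme of the cotangent bundle exactly when that subscheme is isotropic. The subscheme may be singular, non-reduced and non-proper, and the splittings can be chosen functorially. This gives a non-abelian Hodge correspondence in every dimension with no nilpotence hypothesis. It covers logarithmic connections, irregular connections, and reductions of arbitrary holonomic $\mathcal D$-modules. It respects tensor products, pullback and cohomology.

## 1. Introduction

Fix an algebraically closed field $k$ of characteristic $p$ and a smooth variety $X$ over $k$. We identify $X$ with its Frobenius twist as a scheme, and write $F$ for the absolute Frobenius. The crystalline differential operators then form an Azumaya algebra $\mathcal D$ on $T^*X$ [BMR]. Flat connections are $\mathcal D$-modules, and Higgs sheaves are $\mathcal O_{T^*X}$-modules. A splitting of $\mathcal D$ on a closed subscheme $Z$ is therefore a non-abelian Hodge correspondence for objects supported on $Z$.

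There are two main families of such correspondences, contrasted by Barz in [Ba, §1.2]. One allows all Higgs fields but requires $X$ to be a curve. The other allows all dimensions but requires nilpotence. We remove both restrictions in large characteristic, by finding all $Z$ on which $\mathcal D$ splits.

**Definition 1.1.** A closed subscheme $Z\subset T^*X$ is *isotropic* if the symplectic form vanishes on a dense smooth open subset of $Z_{\rm red}$.

### 1.1. Splitting the Azumaya algebra

**Theorem 1.2.** *Let $S$ be of finite type over $\mathbb Z$, let $X\to S$ be smooth and quasi-projective with geometrically connected fibers, and let $Z\subset T^*(X/S)$ be a closed subscheme. There is an integer $p_0$ such that, for every geometric point $t$ of $S$ of characteristic $p>p_0$, the algebra $\mathcal D$ splits on $Z_t$ if and only if $Z_t$ is isotropic.*

**Example 1.3.** Let $Z$ be the graph of a 1-form $\omega$. It is isotropic when $d\omega=0$. For a closed form $\eta$, the connection $d+\eta$ has $p$-curvature $F^*(\eta-C\eta)$, where $C$ is the Cartier operator. So $\mathcal D$ splits on $Z$ once we solve $\eta-C\eta=\omega$. The difficulty in Theorem 1.2 is to carry such a solution across singularities and nilpotents.

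### 1.2. Non-abelian Hodge theory with arbitrary singularities

A *pair* $(X,D)$ is a smooth irreducible quasi-projective variety with a strict normal crossings divisor, possibly empty. A morphism of pairs must send $X_1\setminus D_1$ into $X\setminus D$. On a pair, $\Omega^j$ always means logarithmic forms. Likewise $T^*X$ is the logarithmic cotangent bundle, made into a pair using the preimage of $D$.

Let $X^{(1)}$ be the $p$-th root stack of $X$ along the components of $D$, which is the logarithmic Frobenius twist of [Ba]. A *Higgs sheaf* is a quasicoherent sheaf on $X^{(1)}$ with an integrable logarithmic Higgs field. A *connection* is a quasicoherent sheaf on $X$ with a flat logarithmic connection. Both are modules over $\mathcal O_{T^*X}$, the latter through $p$-curvature. We say they are *supported on* $Z$ if the ideal of $Z$ kills them.

To state a single equivalence of categories, we let $p$ tend to infinity. Let $k_i$, for $i\in\mathbb N$, be countable algebraically closed fields of characteristics $p_i\to\infty$. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$; "almost all $i$" will refer to it. The ultraproduct $\mathbb K=\prod_{\mathcal U}k_i$ is isomorphic to $\mathbb C$. An object $X$ of finite type over $\mathbb K$ has specializations $X_i$ over $k_i$ for almost all $i$ (see §4.1).

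**Definition 1.4.** Let $(X,D)$ be a pair over $\mathbb K$. We treat two cases.

* *The wild case:* $D=\emptyset$ and $X$ is arbitrary. A closed subscheme $Z\subset T^*X$ is *admissible* if it is isotropic.
* *The logarithmic case:* $X$ is projective. A closed subscheme $Z\subset T^*X$ is *admissible* if it is proper.

The category $\operatorname{Conn}_\infty(X,D)$ consists of sequences of connections $M_i$ on $(X_i,D_i)$ such that, for some admissible $Z$, almost every $M_i$ is supported on $Z_i$. Its Hom sets are ultraproducts. We define $\operatorname{Higgs}_\infty(X,D)$ in the same way.

We make three choices, once and for all $X$:

* a ring-theoretic section $\sigma$ of $\prod_{\mathcal U}W_2(k_i)\to\mathbb K$;
* additive sections $s:k_i\to k_i$ of the maps $x\mapsto x-x^{1/p_i}$;
* an isomorphism $\mathbb K\cong\mathbb C$.

The section $\sigma$ exists because the map is a square-zero extension of $\mathbb Q$-algebras and $\mathbb K$ is formally smooth over $\mathbb Q$.

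**Theorem 1.5.** *In both cases there is an equivalence of abelian categories*
$$\mathbf C^{-1}:\operatorname{Higgs}_\infty(X,D)\xrightarrow{\ \sim\ }\operatorname{Conn}_\infty(X,D)$$
*with the following properties.*

1. *It preserves scheme-theoretic supports, and it matches vector bundles of the same rank.*
2. *It is symmetric monoidal.*
3. *Within each case, it commutes with pullback along all morphisms of pairs.*
4. *It identifies Dolbeault cohomology with de Rham cohomology. In the wild case it commutes with $R^jf_*$ for every smooth morphism $f$, proper or not.*

Because of our convention on Frobenius twists, $\mathbf C^{-1}$ is Frobenius-semilinear over the ground field. These categories contain the expected objects.

**Proposition 1.6.**

1. *In the logarithmic case, every sequence of Higgs bundles, or of vector bundles with connection, of bounded rank is an object.*
2. *In the wild case, a sequence of vector bundles with connection of bounded rank is an object whenever the characteristic polynomials of their $p$-curvatures have poles of bounded order at infinity, that is, are specializations of one polynomial over $\mathbb K$.*
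3. *If $k_i=\overline{\mathbb F}_{p_i}$, the reductions of any holonomic $\mathcal D$-module on $X$ form an object of $\operatorname{Conn}_\infty(X,\emptyset)$ in the wild case.*

We also record a consequence for moduli stacks. For a projective pair, rank $r$ connections and rank $r$ Higgs bundles on $X^{(1)}$ have Hitchin morphisms $h_{\rm dR}$ and $h_{\rm Dol}$ to the same base, the Frobenius twist of $\bigoplus_{j=1}^rH^0(X,\operatorname{Sym}^j\Omega^1)$.

**Corollary 1.7.** *Fix $r$ and a family of projective pairs over a base of finite type over $\mathbb Z$. For every geometric fiber of sufficiently large characteristic, and every point $a$ of its Hitchin base over the ground field, the stacks $h_{\rm dR}^{-1}(a)$ and $h_{\rm Dol}^{-1}(a)$ are isomorphic.*

**Warning 1.8.** Our bounds on $p$ are not effective, and we make no claim about stability. In particular, we do not claim that the Higgs sheaves attached to a holonomic $\mathcal D$-module are specializations of one sheaf over $\mathbb K$.

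#### 1.2.1. Relation to work of Groechenig, de Cataldo–Zhang and Barz

For curves, Groechenig [Gr] splits $\mathcal D$ on spectral curves using Tsen's theorem. Logarithmic versions are due to de Cataldo–Zhang [dCZ], Barz [Ba] and Shen [Sh], among others, and Hao [Ha] treats abelian varieties. Barz's theorem holds for all $p$ and étale locally on the Hitchin base, so for curves it is stronger than Corollary 1.7. We use his logarithmic Cartier descent. Choices of Artin–Schreier roots of residues, like our $s$, already appear in [dCZ] and [Sh].

#### 1.2.2. Relation to work of Ogus–Vologodsky and Schepler

Ogus–Vologodsky [OV] use a lift to $W_2(k)$ to split $\mathcal D$ near the zero section, in every characteristic. Schepler [Sc] gives a logarithmic version, and Terentiuk [Te] a treatment by stacks. The gerbe of a 1-form in §2 comes from [OV] and [BB]. The sheaf $\mathcal A$ in §3 is a form of the construction of Deligne–Illusie [DI]. What we add is a splitting around an arbitrary normal crossings divisor, and its descent to singular subschemes.

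#### 1.2.3. Relation to work of Kontsevich and Bitoun

Kontsevich [Kon] proposed studying holonomic $\mathcal D$-modules modulo an infinitely large prime. Bitoun [Bi] proved that their $p$-supports are Lagrangian, and that $\mathcal D$ splits on the *regular locus of the reduced* $p$-support. See also Dodd [Do] on exact Lagrangians. Turning a $\mathcal D$-module into a Higgs sheaf requires a splitting on the whole scheme-theoretic support, and this is what we provide. The "only if" direction of Theorem 1.2 is Bitoun's argument.

#### 1.2.4. Relation to work of Mochizuki and Heuer

Theorem 1.5 is an analogue of Mochizuki's correspondence for wild harmonic bundles [Mo]. The choices $\sigma$ and $s$ play the roles of the lift and the exponential in Heuer's $p$-adic Simpson correspondence [He]. We use neither result.

### 1.3. Organization of this paper

In §2 we describe splittings of $\mathcal D$ through the equation $\xi-C\xi=\lambda$. In §3 we show that a solution on a normal crossings divisor, with two pieces of linear data, gives a splitting on thickenings of the divisor. In §4, Hodge theory supplies these data functorially, and we descend the splittings along blow-ups. This proves Theorem 1.2. The remaining results are proved in §5.

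## 2. The gerbe of a 1-form

In this section and the next, $k$ is algebraically closed of characteristic $p$, and $s$ is an additive section of $x\mapsto x-x^{1/p}$. Apart from the bookkeeping of residues, the material of this section is standard.

### 2.1. Recollections on the Cartier operator

A pair $(Y,B)$ locally has *coordinates*: étale coordinates $x_j$, each a unit or an equation of a component of $B$, such that the $d\log x_j$ are a basis of $\Omega^1$.

**Lemma 2.1.** *Let $A'\le A$ be divisors supported on $B$. On an affine open with coordinates:*

1. *every closed $\gamma\in\Omega^1(A)$ can be written $\sum a_j^p\,d\log x_j+du$ with $a_j^p,u\in\mathcal O(A)$, and then $C\gamma=\sum a_j\,d\log x_j$;*
2. *closed sections of $\Omega^1(A)/\Omega^1(A')$ lift to closed sections of $\Omega^1(A)$;*
3. *a function $u$ with $du=0$ is a $p$-th power.*

*The same holds after completion along a closed subset.*

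*Proof.* The decomposition $\mathcal O=\bigoplus_{0\le v_j<p}\mathcal O^px^v$ grades all these complexes by $(\mathbb Z/p)^{\dim Y}$. In degree $0$ the differential vanishes. In a degree $v$ with $v_j\ne0$, contraction with $v_j^{-1}x_j\partial_j$ is a contracting homotopy. ∎

We also use the following facts (see [Ka, §7]). The operator $C$ commutes with pullback. The $p$-curvature of $d+\gamma$ is $F^*(\gamma-C\gamma)$. A closed form without poles that is fixed by $C$ is locally $d\log$ of a unit; this is Cartier descent in rank one, and it holds on completions too. Finally, for a closed logarithmic form $\gamma$ and a $k$-point $y$ of a component $B_j$, Lemma 2.1 gives
$$\operatorname{res}_j(C\gamma)(y)=\operatorname{res}_j(\gamma)(y)^{1/p}.\tag{2.1}$$

### 2.2. Defining the gerbe

**Construction 2.2.** Let $(P,D)$ be a pair, $Z\subset P$ a closed subset, and $\lambda\in H^0(P,\Omega^1)$. Assume that each $\operatorname{res}_j\lambda$ takes finitely many values on $(Z\cap D_j)(k)$. Let $\widehat{\mathcal O}$ be the structure sheaf of the completion of $P$ along $Z$, viewed on the étale site of $Z$.

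Let $\mathcal G_\lambda$ be the stack associated to the following prestack. Its objects are the closed logarithmic forms $\xi$ on the completion with
$$\xi-C\xi=\lambda,\qquad \operatorname{res}_j\xi(z)=s\big(\operatorname{res}_j\lambda(z)\big)\ \text{ at all $k$-points $z$ over } Z\cap D_j.\tag{2.2}$$
A morphism $\xi\to\xi'$ is a unit $g$ with $\xi'=\xi+d\log g$.

This is a gerbe banded by $\widehat{\mathcal O}^\times$. To see this, write $\lambda=\sum y_j\,d\log x_j$ in coordinates. Étale locally, $\xi=\sum b_j^p\,d\log x_j$ is an object for suitable roots of $b_j^p-b_j=y_j$. The difference of two objects is fixed by $C$ and has no residues, so it is locally $d\log$ of a unit. An automorphism has the form $g=c^p$, and we identify it with $c$.

For a closed subscheme $T$ with support $Z$, we write $\mathcal G_\lambda|_T$ for the pushout along $\widehat{\mathcal O}^\times\to\mathcal O_T^\times$. Since $s$ is additive, (2.2) is preserved by sums and by pullback along morphisms of pairs. Hence $\mathcal G_{\lambda+\lambda'}$ is the product of the gerbes $\mathcal G_\lambda$ and $\mathcal G_{\lambda'}$, and $f^*\mathcal G_\lambda=\mathcal G_{f^*\lambda}$.

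### 2.3. Relation to connections

Suppose now that $q:P\to X$ is smooth, that the divisor of $P$ is the preimage of that of $X$, and that $\lambda$ is a section of $q^*\Omega^1_X\subset\Omega^1_P$. Put $T^F=X\times_{F,X}T$.

**Proposition 2.3.** *A section of $\mathcal G_\lambda|_T$ determines a line bundle $L$ on $T^F$ with a flat $\mathcal O_T$-linear logarithmic connection of $p$-curvature $\lambda$. This assignment takes sums to tensor products and commutes with pullback in $(P\to X,T)$. If $D=\emptyset$ and $\lambda$ is the tautological form on $P=T^*X$, then $\mathcal G_\lambda|_T$ is the gerbe of splittings of $\mathcal D|_T$.*

*Proof.* Consider the map of complexes
$$\iota:F_*\Omega_X^\bullet\otimes_{\mathcal O_X}\widehat{\mathcal O}\to\widehat\Omega_P^\bullet,\qquad \omega\otimes b\mapsto b^p\,q^*\omega.$$
Extend coordinates on $X$ to coordinates on $P$. The monomial decomposition shows that $\iota$ is injective, and that its image in degree zero consists of the functions $g$ with $dg\in q^*\Omega^1_X$.

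Let $\mathcal S$ be the stack generated by the closed 1-forms $\xi$ in the source for which $d+\xi$ has $p$-curvature $\lambda$ and $\iota\xi$ satisfies the residue condition of (2.2). Morphisms are given by units, as before.

For closed $\omega$, the $p$-curvature of $d+\omega\otimes b$ is $b^pq^*\omega-b\,q^*C\omega$, which equals $(1-C)\iota(\omega\otimes b)$. So $\iota$ defines a functor $\mathcal S\to\mathcal G_\lambda$. It is fully faithful by the first paragraph. The local objects written down in Construction 2.2 can be taken in its image, so it is an equivalence.

Restricting $d+\xi$ to $T^F$ gives $L$, and the band acts on $L$ through $\mathcal O_T^\times$. The compatibilities hold because $\iota$ is additive and natural. In the last case, $L$ is a $\mathcal D|_T$-module which is locally free of rank $p^{\dim X}$ over $\mathcal O_T$, so it is a splitting. A morphism of $\mathbb G_m$-gerbes is an equivalence. ∎

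## 3. Splitting around a normal crossings divisor

### 3.1. The setup

A *setup* consists of:

* a projective pair $(Y,B)$ over $k$, with a lift $(\tilde Y,\tilde B)$ to $W_2(k)$;
* two unions $E$ and $B_\infty$ of components of $B$, with no component in common;
* an integer $0\le m<p$.

A morphism of setups is a morphism of pairs $f:Y_1\to Y$ with a lift $\tilde f$ that pulls back equations of components of $\tilde B$ to monomials times units. We require $f(E_1)\subset E$, $f^{-1}B_\infty\subset B_{1,\infty}$ and $mf^*B_\infty\le m_1B_{1,\infty}$.

**Notation 3.1.** Put $I=\mathcal O(-E)$, and write $|_E$ for $\otimes\,\mathcal O_E$. Let $\Omega_{\rm cl}$, $\Omega_{{\rm cl},I}$ and $\Omega_{{\rm cl},E}$ be the sheaves of closed sections of
$$\Omega^1(mB_\infty),\qquad I\Omega^1(mB_\infty),\qquad \Omega^1(mB_\infty)|_E.$$
By Lemma 2.1, $\Omega_{{\rm cl},E}=\Omega_{\rm cl}/\Omega_{{\rm cl},I}$. As $m<p$, the operator $C$ maps these three sheaves to $\Omega^1$, $I\Omega^1$ and $\Omega^1|_E$ respectively.

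### 3.2. An extension of the sheaf of closed forms

Let $\phi$ be a local lift of $F$ with $\phi^*\mathcal O(-\tilde B_j)=\mathcal O(-p\tilde B_j)$ for all $j$. Then $\zeta_\phi=p^{-1}\phi^*$ is a $p$-linear map from $\Omega^1$ to closed logarithmic forms, and $C\zeta_\phi=1$.

Let $f$ be a morphism of setups, with such local lifts $\phi$ and $\phi_1$. There is a unique $p$-linear map $h:f^{-1}\Omega^1_Y\to\mathcal O_{Y_1}$ with
$$\phi_1^*\tilde f^*\tilde g=(\tilde f^*\phi^*\tilde g)\,\big(1+p\,h(d\log g)\big)\tag{3.1}$$
whenever $\tilde g$ is a monomial times a unit. It satisfies $\zeta_{\phi_1}f^*-f^*\zeta_\phi=dh$, and these maps $h$ add under composition. See [DI, §§2, 4.2] and [EV, §§9–10].

**Construction 3.2.** Put $\mathcal A_\phi=\Omega^1\oplus\mathcal O(mB_\infty)$, and define
$$\partial(\omega,u)=\zeta_\phi\omega+du,\qquad f^*(\omega,u)=(f^*\omega,\ f^*u-h(\omega)).$$
Then $\partial f^*=f^*\partial$. Taking $f=\mathrm{id}$ glues the $\mathcal A_\phi$ to a sheaf $\mathcal A$, with a map $\partial:\mathcal A\to\Omega_{\rm cl}$, functorially in the setup. The subsheaves $I\Omega^1\oplus I(mB_\infty)$ glue to $\mathcal A_I\subset\mathcal A$. Put $\mathcal A_E=\mathcal A/\mathcal A_I$.

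**Lemma 3.3.** *With first map $x\mapsto(0,x^p)$, the following sequences are exact:*
$$0\to\mathcal O\to\mathcal A\to\Omega_{\rm cl}\to0,\qquad 0\to I\to\mathcal A_I\to\Omega_{{\rm cl},I}\to0,\qquad 0\to\mathcal O_E\to\mathcal A_E\to\Omega_{{\rm cl},E}\to0.$$

*Proof.* For closed $\gamma$, the form $\gamma-\zeta_\phi C\gamma$ is killed by $C$. By Lemma 2.1 it equals $du$, where $u$ satisfies the same bounds on zeros and poles as $\gamma$. Thus $\gamma=\partial(C\gamma,u)$.

If $\partial(\omega,u)=0$, applying $C$ gives $\omega=0$. Then $u=x^p$, and $x$ is regular because $m<p$. If $u$ vanishes on $E$, so does $x$. This proves the first two sequences, and the third is their quotient. ∎

In particular, each $\eta\in H^0(E,\Omega_{{\rm cl},E})$ defines an $\mathcal O_E$-torsor $\mathcal Q_\eta=\partial^{-1}(\eta)$.

For a unit $\tilde g$ on $\tilde Y$, write $\phi^*\tilde g=\tilde g^p(1-p\,\ell_\phi(\tilde g))$ and put
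$$\ell(\tilde g)=(d\log g,\ \ell_\phi(\tilde g))\in\mathcal A_\phi.$$
By (3.1), this is a homomorphism to $\mathcal A$ which is independent of $\phi$ and functorial. Direct computation gives
$$\partial\ell(\tilde g)=d\log g,\qquad \ell(\tilde c^{\,p})=0,\qquad \ell(1+px)=(0,-x^p).\tag{3.2}$$

### 3.3. The splitting

Fix $1\le N\le p$. Let $\lambda\in H^0(Y,\Omega^1(mB_\infty))$ satisfy the residue hypothesis of Construction 2.2 along $E\setminus B_\infty$.

**Definition 3.4.** A *splitting datum of order $N$* for $\lambda$ consists of:

1. a section $\eta\in H^0(E,\Omega_{{\rm cl},E})$ with $\eta-C\eta=\lambda|_E$, satisfying the residue condition of (2.2) outside $B_\infty$;
2. a closed lift $\tilde\eta$ of $\eta$ to $\tilde E\setminus\tilde B_\infty$;
3. an $\mathcal O$-torsor $\mathcal Q$ on $NE$, with an isomorphism $\mathcal Q|_E\cong\mathcal Q_\eta$.

Splitting data can be added, pulled back, and restricted to smaller $N$.

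**Theorem 3.5.** *A splitting datum of order $N$ determines a section of $\mathcal G_\lambda$ over $NE\setminus B_\infty$. This construction is compatible with sums, morphisms of setups, and decreasing $N$.*

*Proof.* We remove $B_\infty$ and complete along $E$, without changing notation. All sheaves are on the Zariski site.

*Step 1: formal solutions.* Let $\mathcal E$ be the sheaf of closed logarithmic forms $\xi$ with $\xi|_E=\eta$ and $\xi-C\xi=\lambda$. These are objects of $\mathcal G_\lambda$.

They exist locally. Lift $\eta$ to a closed form $\xi_0$, and put $\mu=\lambda-(1-C)\xi_0\in I\Omega^1$. Since $\zeta_\phi(I^a\Omega^1)\subset I^{pa}\Omega^1$, the series
$$\xi=\xi_0-\sum_{n\ge1}\zeta_\phi^n\mu$$
converges, and it lies in $\mathcal E$.

Two sections of $\mathcal E$ differ locally by $d\log g$ with $g\in1+I$. Indeed, let $\gamma\in I^a\Omega^1$ be closed and fixed by $C$, with $a\ge1$. Lemma 2.1 gives $\gamma-\zeta_\phi\gamma=du$ with $u\in I^a$. Then $\gamma-d\log(1+u)$ lies in $I^{a+1}\Omega^1$, and it is again closed and fixed by $C$. Iterate, and take the convergent product.

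*Step 2: rigidifying the solutions.* Let $\mathcal T$ be the sheaf of triples $(\xi,\tilde\xi,\beta)$ in which:

* $\xi\in\mathcal E$;
* $\tilde\xi$ is a closed section of $\tilde\Omega^1/\tilde I^N\tilde\Omega^1$ which lifts $\xi \bmod I^N$ and restricts to $\tilde\eta$;
* $\beta:\partial^{-1}(\xi)|_{NE}\to\mathcal Q$ is an isomorphism of $\mathcal O$-torsors extending the given one on $E$.

The complex $\tilde I\tilde\Omega^\bullet/\tilde I^N\tilde\Omega^\bullet$ is acyclic. Indeed, it is filtered by complexes $\tilde\Omega^\bullet(-\sum a_l\tilde E_l)|_{\tilde E_j}$ with $1\le a_j<N\le p$. On such a piece, the Lie derivative along $x_j\partial_j$ is null-homotopic and is multiplication by the unit $a_j$.

So closed extensions of $\tilde\eta$ form a torsor under $\tilde I/\tilde I^N$, acting through $d$, and the same is true modulo $p$. For fixed $\xi$, the possible $\tilde\xi$ therefore form a torsor under $I/I^N$, where $y$ acts by adding $p\,dy$. The possible $\beta$ also form a torsor under $I/I^N$. Hence $\mathcal T\to\mathcal E$ is a torsor under $(I/I^N)^2$.

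*Step 3: a group action.* Let $\tilde g\in1+\tilde I$ act on $\mathcal T$ as follows. It adds $d\log g$ to $\xi$ and $d\log\tilde g$ to $\tilde\xi$. It transports $\beta$ along the translation
$$\partial^{-1}(\xi)\xrightarrow{\ +\,\ell(\tilde g)\ }\partial^{-1}(\xi+d\log g),$$
which is the identity on $E$ because $\ell(\tilde g)\in\mathcal A_I$.

By Step 1, the action on $\mathcal E$ is locally transitive. The stabilizer of $\xi$ consists of the elements
$$\tilde g=\tilde c^{\,p}(1+px),\qquad c\in1+I,\quad x\in I.$$
Such an element adds $p\,d(\log c+x)$ to $\tilde\xi$, where $\log$ is truncated modulo $I^N$. By (3.2), it adds $x$ to $\beta$. So it acts on the fiber of $\mathcal T$ over $\xi$ through
$$(c,x)\longmapsto(\log c+x,\ x)\in(I/I^N)^2.$$
As $N\le p$, this map is surjective with kernel $(1+I^N)\times I^N$.

*Step 4: gluing.* By Step 3, any two sections of $\mathcal T$ are locally related by some $\tilde g$, and its reduction $g$ is unique up to a factor $c^p$ with $c\in1+I^N$. Such a factor is the identity automorphism in $\mathcal G_\lambda|_{NE}$.

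Thus the objects $\xi$ underlying any two local sections of $\mathcal T$ are canonically isomorphic in $\mathcal G_\lambda|_{NE}$. Uniqueness gives the cocycle condition, so these objects glue to a global section.

Sums, pullback and truncation induce equivariant maps of the sheaves $\mathcal T$, lying over the same operations on $\xi$ and $g$. This gives the stated compatibilities, including associativity, commutativity and compatibility with composition. ∎

## 4. Splitting on isotropic subschemes

### 4.1. Specialization and germs

A finite diagram of finite type schemes and coherent sheaves over $\mathbb K$ descends to a finitely generated subring $R\subset\mathbb K$. The inclusion comes from homomorphisms $R\to k_i$ for almost all $i$, and base change along these defines the specializations. Any two choices agree for almost all $i$. A property that holds over a dense open subset of $\operatorname{Spec}R$ holds for almost all $i$. In particular, for $T$ projective and $\mathcal F$ coherent,
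$$H^j(T,\mathcal F)=\textstyle\prod_{\mathcal U}H^j(T_i,\mathcal F_i).\tag{4.1}$$
The restriction $\sigma|_R$ comes from homomorphisms $R\to W_2(k_i)$. So $\sigma$ lifts the specializations of all pairs, morphisms and closed forms to $W_2(k_i)$ simultaneously.

**Lemma 4.1.** *Let $\omega$ be a differential form on a smooth $\mathbb K$-variety $P$. Let $W\to P$ be of finite type, and let $Z$ be the closure of its image. Then $\omega$ vanishes on a dense smooth open subset of $Z_{\rm red}$ if and only if it pulls back to zero on every smooth variety mapping to $W$.*

*Proof.* In characteristic zero, pullback of forms along a dominant map of smooth varieties is injective. This proves "if". Conversely, let a smooth variety $V$ map to $W$, and hence to a component of $Z$. Some smooth variety dominating $V$ maps compatibly to a resolution of that component, and $\omega$ vanishes on the resolution. ∎

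**Definition 4.2.** A *germ* is a triple $(P,Z,\lambda)$ over $\mathbb K$ as in Construction 2.2. It is *admissible* if either

* $P$ has empty divisor, and $d\lambda$ pulls back to zero on every smooth variety mapping to $Z$; or
* $Z$ is proper.

Let $J$ be the ideal of $Z$, and put $Z_N=V(J^N)$. We define the groupoid
$$\operatorname{Sec}(P,Z,\lambda)=\varprojlim_N\ \textstyle\prod_{\mathcal U}\mathcal G_{\lambda_i}(Z_{N,i}),$$
where the limit is a 2-limit. Replacing the $Z_N$ by a cofinal system of thickenings does not change it.

**Theorem 4.3.** *Every admissible germ has a distinguished object $\tau(P,Z,\lambda)\in\operatorname{Sec}(P,Z,\lambda)$. Whenever the germs involved are admissible, there are isomorphisms*
$$\tau(\lambda)\cdot\tau(\lambda')\cong\tau(\lambda+\lambda'),\qquad f^*\tau(P,Z,\lambda)\cong\tau(P_1,Z_1,f^*\lambda),$$
*the second for any morphism of pairs $f$ with $f(Z_1)\subset Z$. They are associative, commutative, and compatible with composition and with each other.*

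We treat normal crossings divisors first, and then descend.

### 4.2. Splitting data from Hodge theory

Let $(Y,B)$ be a projective pair over $\mathbb K$, with $E$ and $B_\infty$ as in §3.1.

**Lemma 4.4.** *Every global section of $\Omega^1|_E$ is closed.*

*Proof.* We may check this on a component $E_j$, with normal bundle $\mathcal N$. Give $\mathbb P(\mathcal N\oplus\mathcal O)$ the divisor formed by its two sections and the preimage of $(B-E_j)|_{E_j}$. Then $\Omega^\bullet|_{E_j}$ is the complex of $\mathbb G_m$-invariant logarithmic forms on this projective pair. Global logarithmic forms are closed [De, II, 3.2.14]. ∎

**Proposition 4.5.** *Let $(Y\setminus B_\infty,E\setminus B_\infty,\lambda)$ be a germ such that $\lambda|_E$ is closed. Then its groupoid $\operatorname{Sec}$ has a distinguished object $\tau_Y(\lambda)$. It is additive in $\lambda$, and functorial for morphisms of projective pairs with $f(E_1)\subset E$ and $f^{-1}B_\infty\subset B_{1,\infty}$.*

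*Proof.* Choose $m$ bounding the poles of $\lambda$, and fix $N$. For almost all $i$ we have $m,N<p_i$, and $\sigma$ makes $Y_i$ a setup. By Theorem 3.5, it suffices to construct splitting data additively and functorially, compatibly with changes of $m$ and $N$.

*The form $\eta$.* Let $V$ be a finite-dimensional $k_i$-vector space with a $p_i^{-1}$-linear operator $C$. It decomposes canonically as
$$V=V_{\rm nil}\oplus(V^{C=1}\otimes_{\mathbb F_{p_i}}k_i).$$
Define $s_V$ to be $\sum_{n\ge0}C^n$ on the first summand and $1\otimes s$ on the second. This is an additive section of $1-C$, natural for linear maps that commute with $C$.

Take $V=H^0(E_i,\Omega_{{\rm cl},E})$. The Cartier operator maps $V$ to $H^0(E_i,\Omega^1|_E)$. By Lemma 4.4 and (4.1), this space lies in $V$ for almost all $i$. Put $\eta_i=s_V(\lambda_i|_E)$. By (2.1), each residue at a point outside $B_\infty$ is a linear map $V\to k_i$ commuting with $C$. So naturality gives the residue condition.

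*The lift $\tilde\eta$.* By (4.1), the $\eta_i$ are the specializations of one closed form $\eta$ over $\mathbb K$. Lift it using $\sigma$.

*The torsor $\mathcal Q$.* By (4.1) in degrees $0$ and $1$, the $\mathcal Q_{\eta_i}$ come from an $\mathcal O_E$-torsor $\mathcal Q_\eta$ over $\mathbb K\cong\mathbb C$, unique up to unique isomorphism.

The mixed Hodge structure on $H^1(E,\mathbb C)$ has weights $0$ and $1$. Resolving $\mathcal O_E$ by the structure sheaves of the strata shows that $H^1(E,\mathbb C)/F^1=H^1(E,\mathcal O)$ [De, III]. Hence the functorial subspace $\overline{F^1}+W_0$ maps isomorphically to $H^1(E,\mathcal O)$.

So $\mathcal Q_\eta^{\rm an}$ has a reduction to a $\mathbb C$-torsor with class in this subspace. The reduction is unique up to unique isomorphism, because $H^0(E,\mathbb C)=H^0(E,\mathcal O)$. Push it out along $\mathbb C\to\mathcal O_{NE}^{\rm an}$, apply GAGA, and specialize. This gives $\mathcal Q$.

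Each of the three steps is additive and functorial. ∎

### 4.3. Descent along blow-ups

Let $(P,Z,\lambda)$ be a germ, and let $\pi:P'\to P$ be a projective birational morphism with $P'$ smooth. Put $Z'_N=\pi^{-1}(Z_N)$. Using these thickenings and the pulled-back gerbes, define $\operatorname{Sec}(P')$ as in Definition 4.2.

The gerbe has a unique section, up to isomorphism, over a $k_i$-point of $Z_i$. So an object of $\operatorname{Sec}(P')$ defines a line bundle on each reduced fiber over $Z_i$. We say it has *degree zero* if, for almost all $i$, these line bundles have degree zero on all complete curves in the fibers.

**Lemma 4.6.** *The functor $\pi^*:\operatorname{Sec}(P)\to\operatorname{Sec}(P')$ is fully faithful. If $\pi$ is a composite of blow-ups with smooth centers lying over $Z$, then every object of degree zero lies in its essential image.*

*Proof.* We have $\pi_*\mathcal O_{P'}=\mathcal O_P$. By [EGA III, 4.1.7], the map
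$$\{\mathcal O_{Z_N}\}_N\longrightarrow\{\pi_*\mathcal O_{Z'_N}\}_N\tag{4.2}$$
is an isomorphism of pro-systems of rings. Each map witnessing this specializes to almost all $i$, and induces a map on units. Full faithfulness follows.

For the second claim it suffices to treat one blow-up. Indeed, a descended object still has degree zero, because every curve downstairs is dominated by a curve upstairs. Let $G$ be the exceptional divisor, a projective bundle over the center, and let $\mathfrak e=\mathcal O(-G)$. We have $J\mathcal O_{P'}\subset\mathfrak e$.

Fix $N$. The ideals $(J^N\mathcal O_{P'}:\mathfrak e^b)$ are constant from the first $b$ at which two consecutive ones agree. From then on,
$$\mathfrak e^b\mathcal O_{Z'_N}/\mathfrak e^{b+1}\mathcal O_{Z'_N}\cong\mathcal F(b)\tag{4.3}$$
for a fixed coherent sheaf $\mathcal F$ on $G$. Choose $a\ge N$ in this range such that $\mathcal F$ is $a$-regular over the center, in the sense of Castelnuovo–Mumford. These are finitely many conditions. So, for almost all $i$, both (4.3) and $R^1\pi_*\mathcal F(b)=0$ hold for *all* $b\ge a$. Fix such an $i$.

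Work étale locally on $Z$, over an affine base. Let $\mathcal L$ be a line bundle on $Z'_a$ of degree zero on the fibers. We claim that $\mathcal L_N=\mathcal L|_{Z'_N}$ is trivial locally on the base.

This is clear away from the center. Near the center, we may assume that $\mathcal L|_G$ is trivial. A generator extends to $aG\subset Z'_a$, because $R^1\pi_*\mathcal O_G(b)=0$ for $b\ge0$. It gives a generator of $\mathcal L_N/\mathfrak e^a\mathcal L_N$.

By Serre vanishing, $R^1\pi_*(\mathfrak e^b\mathcal L_N)=0$ for $b\gg0$. Descending induction using (4.3) gives the same for $b=a$. So the generator lifts to a section of $\mathcal L_N$. This section generates along $G$, and hence, by properness, over a neighborhood of the center. The claim follows.

Now take an object of degree zero. By the claim, its restriction to $Z'_N$ is, locally on $Z$, the pullback of a section of $\mathcal G_\lambda$. It therefore defines a section of the pushout of $\mathcal G_\lambda$ along $\widehat{\mathcal O}^\times\to(\pi_*\mathcal O_{Z'_N})^\times$. These sections are compatible in $N$, so (4.2) turns them into the required object of $\operatorname{Sec}(P)$. ∎

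### 4.4. The proof of Theorem 4.3

Let $(P,Z,\lambda)$ be admissible, and let $D$ be the divisor of $P$. Put
$$P^+=P\times\mathbb A^1,\qquad Z^+=Z\times\{0\},\qquad U=(P\setminus D)\times\mathbb G_m.$$
Give $P^+$ the divisor $D\times\mathbb A^1$ and the pullback of $\lambda$. We construct a section on the germ $(P^+,Z^+,\lambda)$, and then define $\tau$ by restricting it to $P\times\{0\}$. The extra factor ensures that every morphism of germs sends $U_1$ into $U$, which misses $Z^+$.

A *model* is a projective pair $(Y,B)$ with $Y\setminus B=U$, together with $E$ and $B_\infty$ as in §3.1, such that:

* the identity of $U$ extends to a proper map $\pi:Y\setminus B_\infty\to P^+$;
* $\pi^{-1}(Z^+)=E\setminus B_\infty$ as sets.

Resolution and principalization in characteristic zero [Kol, Ch. 3] give three facts. There is a model for which $\pi$ is a composite of blow-ups with smooth centers over $Z^+$. Any two models are dominated by a third. Given a morphism of germs and a model of the target, the map $U_1\to U$ extends to every sufficiently large model of the source.

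Such extensions satisfy $f(E_1)\subset E$ and $f^{-1}B_\infty\subset B_{1,\infty}$, because $\pi$ is proper. So they are morphisms as in Proposition 4.5.

*The form $\pi^*\lambda|_E$ is closed on every model.* In the first case of Definition 4.2, $\pi^*\lambda$ is regular outside $B_\infty$. Its differential pulls back to zero on each component of $E\setminus B_\infty$, so it has zero image in $\Omega^2|_E$. In the second case, $E\setminus B_\infty$ is proper, so $E$ misses $B_\infty$ and Lemma 4.4 applies.

Proposition 4.5 now gives objects $\tau_Y$, compatible under all maps of models.

*Each $\tau_Y$ has degree zero.* Fix $i$ and a point of $Z_i^+$, and choose an object $\xi_0$ of the gerbe on an étale neighborhood of it. By construction, $\tau_Y$ is glued from forms $\xi_\alpha$ by units $g_{\alpha\beta}\in1+I$. After refining the cover, choose isomorphisms $u_\alpha:\pi^*\xi_0\to\xi_\alpha$. The line bundle comparing $\tau_Y$ with $\pi^*\xi_0$ has a cocycle $c_{\alpha\beta}$ with
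$$c_{\alpha\beta}^{\,p}=u_\beta^{-1}g_{\alpha\beta}u_\alpha.$$
On $E$ the right side is a coboundary. So the line bundle is $p$-torsion there, and has degree zero on complete curves.

Apply Lemma 4.6 to a model obtained by blow-ups over $Z^+$. It yields an object of $\operatorname{Sec}(P^+,Z^+,\lambda)$. Since any two models are dominated by a third and pullback is fully faithful, this object pulls back to $\tau_Y$ on *every* model, compatibly. This property characterizes it up to unique isomorphism.

By full faithfulness, the isomorphisms of Proposition 4.5 for sums and pullbacks descend uniquely. The identities among them can be checked on sufficiently large models, where they hold. ∎

### 4.5. The converse

The following argument is due to Bitoun [Bi].

**Proposition 4.7.** *Let $D=\emptyset$, and let $Z\subset T^*X$ be closed over $\mathbb K$. Suppose that, for almost all $i$, $\mathcal D$ splits over the residue field of every generic point of $Z_i$. Then $Z$ is isotropic.*

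*Proof.* Write a smooth irreducible open subset of $Z_{\rm red}$ as $Y\setminus B$, for a projective pair $(Y,B)$. The tautological form restricts to some $\lambda\in H^0(Y,\Omega^1(mB))$ with $m\ge0$. By Proposition 2.3 and functoriality of the gerbe, there is a closed rational form $\eta$ on $Y_i$ with $\eta-C\eta=\lambda_i$.

At the generic point of a component of $B_i$, let $n$ be minimal with $\eta\in\Omega^1(nB)$. Lemma 2.1 gives $C\eta\in\Omega^1(\lfloor n/p_i\rfloor B)$, and therefore $n\le m$. Once $p_i>m$, the form $C\eta$ is logarithmic at this point, and so is $d\lambda_i=-dC\eta$.

It follows that $d\lambda$ is a global logarithmic 2-form over $\mathbb K$. Such forms inject into $H^2_{\rm dR}(Y\setminus B)$ [De, II, 3.2.13–14]. Since $d\lambda$ is exact, it vanishes. ∎

*Proof of Theorem 1.2.* Suppose the statement fails at geometric points $t_i$ with $p_i\to\infty$. We may take their fields countable, since a splitting descends to a countable algebraically closed subfield. The $t_i$ define a $\mathbb K$-point of $S$. Its fiber $Z$ is isotropic exactly when almost all $Z_{t_i}$ are.

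If $Z$ is isotropic, then Lemma 4.1, Theorem 4.3 and Proposition 2.3 split $\mathcal D$ on almost all $Z_{t_i}$. If it is not, Proposition 4.7 shows that $\mathcal D$ is non-split on almost all $Z_{t_i}$. Either conclusion contradicts the choice of the $t_i$. ∎

## 5. Non-abelian Hodge theory

### 5.1. The equivalence

Frobenius factors as $X\xrightarrow{F_\Theta}X^{(1)}\to X$. Logarithmic Cartier descent [Ba, §§1.1, 3.2] says that $F_\Theta^*$ is a tensor equivalence from quasicoherent sheaves on $X^{(1)}$ to logarithmic connections of $p$-curvature zero. It commutes with pullback of pairs.

In coordinates this is elementary. Zero $p$-curvature means that the commuting operators $\nabla(x_j\partial_j)$ equal their own $p$-th powers. They then define a $(\mathbb Z/p)^{\dim X}$-grading, which is a descent datum for $F_\Theta$.

**Construction 5.1.** Let $Z\subset T^*X$ be admissible, and let $\lambda$ be the tautological form. Theorem 4.3 and Proposition 2.3 give, for almost all $i$, a line bundle $L_Z$ on $Z_i^F$ with a connection of $p$-curvature $\lambda$. These are compatible with inclusions $Z\subset Z'$. We now omit the index $i$.

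Let $\mathcal H$ be a Higgs sheaf supported on $Z$. Then $F_\Theta^*\mathcal H$ is an $\mathcal O_{Z^F}$-module with an $\mathcal O_Z$-linear connection of $p$-curvature zero. Define
$$\mathbf C^{-1}(\mathcal H)=F_\Theta^*\mathcal H\otimes_{\mathcal O_{Z^F}}L_Z.$$
Its $p$-curvature is $\lambda$, so it is supported on $Z$.

*Proof of Theorem 1.5 (1)–(3).* Both categories are closed under subquotients and extensions among all sequences, so they are abelian.

A connection $M$ supported on $Z$ is an $\mathcal O_{Z^F}$-module through its $p$-curvature. Then $M\otimes L_Z^{-1}$ has $p$-curvature zero and a horizontal action of $\mathcal O_Z$. By Cartier descent it comes from a unique Higgs sheaf supported on $Z$. This gives the inverse functor.

(1) The equivalence is $\mathcal O_Z$-linear, so it preserves supports. A vector bundle has support finite over $X$. The restriction of $L_Z$ to such a support is trivial locally on $X$, since line bundles on semilocal rings are trivial. Thus, when either side is a vector bundle,
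$$\mathbf C^{-1}(\mathcal H)\cong F_\Theta^*\mathcal H\quad\text{as $\mathcal O_{Z^F}$-modules, locally on }X.\tag{5.1}$$
As $F_\Theta$ is faithfully flat, the claim follows.

(2) Let $\mathcal H_1,\mathcal H_2$ be supported on $Z_1,Z_2$. Consider $Z_1\times_XZ_2$ inside $P=T^*X\times_XT^*X$. Its scheme-theoretic image $Z$ under addition is admissible, by Lemma 4.1 or by properness, and it supports $\mathcal H_1\otimes\mathcal H_2$. On $P$ we have $\mathrm{add}^*\lambda=\mathrm{pr}_1^*\lambda+\mathrm{pr}_2^*\lambda$. Theorem 4.3 and Proposition 2.3 therefore give
$$\mathrm{add}^*L_Z\cong\mathrm{pr}_1^*L_{Z_1}\otimes\mathrm{pr}_2^*L_{Z_2},$$
associatively and commutatively. This is the monoidal structure. The unit is preserved because $\lambda$ pulls back to zero along the zero section, and additivity trivializes $\tau(X,X,0)$.

(3) For $f:X_1\to X$, consider $X_1\times_XZ$ inside $P=X_1\times_XT^*X$. Its scheme-theoretic image $Z_1\subset T^*X_1$ is admissible for the same reasons, and it supports $f^*\mathcal H$. The two tautological forms have the same pullback to $P$. So $L_Z$ and $L_{Z_1}$ have canonically isomorphic pullbacks to $(X_1\times_XZ)^F$. This gives $f^*\mathbf C^{-1}\cong\mathbf C^{-1}f^*$. ∎

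### 5.2. Cohomology and direct images

*Proof of Theorem 1.5 (4).* Let $f:X\to S$ be a smooth morphism in the wild case, or the map to a point in the logarithmic case. The functors $R^jf_*$ are the direct images of the relative de Rham or Dolbeault complex, with their Gauss–Manin connection or Higgs field. We show that they form universal $\delta$-functors on our categories.

*A local description.* Suppose first that $X$ and $S$ are affine and that $X$ has coordinates. Put $\Gamma=X\times_ST^*S\subset T^*X$, $A=\mathcal O(T^*X)$ and $A_0=\mathcal O(\Gamma)$.

On either side, objects over $k_i$ are modules over an algebra $R$ which is finite free over its central subring $A$. For connections, $R$ is the ring of logarithmic differential operators. For Higgs sheaves, write $D=\{x_1\cdots x_e=0\}$. Then $R$ is the smash product algebra whose modules are the $(\mathbb Z/p)^e$-graded modules over $A[x_1^{1/p},\dots,x_e^{1/p}]$.

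The Spencer or Koszul resolution gives
$$R^jf_*M=\operatorname{Ext}^j_R(K,M).$$
Here $K$ is $f^*\mathcal D_S$ for connections and $f^*\operatorname{Sym}T_S$ for Higgs sheaves; it is the unit object when $S$ is a point. It is a finite projective $A_0$-module, and $\mathcal O(T^*S)$ acts on it through $A_0$.

*Supports.* If $M$ is supported on $Z$, this description shows that $R^jf_*M$ is supported on the scheme-theoretic image of $Z\cap\Gamma$ in $T^*S$. That image is admissible by Lemma 4.1. In general, use the Čech spectral sequence of a finite affine cover defined over $\mathbb K$. It replaces the image by a thickening of order independent of $i$. So the $R^jf_*$ preserve our categories.

*Effaceability.* In the affine situation, let $\mathfrak a\subset A$ be the ideal of $Z$. By Artin–Rees over $\mathbb K$, there is an $n$ such that
$$\operatorname{Tor}_j^A(A_0,A/\mathfrak a^n)\to\operatorname{Tor}_j^A(A_0,A/\mathfrak a)$$
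is zero for all $j>0$. Only finitely many $j$ occur, so the same holds for almost all $i$. It then also holds with $K$ in place of $A_0$.

Embed $M$ in an injective $R$-module $Q$. Since $R$ is flat over $A$, the module $Q$ is also injective over $A$. Write $Q[\mathfrak a^n]$ for the submodule killed by $\mathfrak a^n$, so that $Q[\mathfrak a^n]=R\operatorname{Hom}_A(A/\mathfrak a^n,Q)$. By adjunction,
$$\operatorname{Ext}^j_R(K,Q[\mathfrak a^n])=\operatorname{Hom}_R\big(\operatorname{Tor}^A_j(K,A/\mathfrak a^n),Q\big).$$
Hence the embedding $M\subset Q[\mathfrak a]\subset Q[\mathfrak a^n]$ induces zero on $R^jf_*$ for $j>0$.

For general $X$, do this on each member of a finite affine cover, push forward to $X$, and take the direct sum. This embeds $M$ in an object supported on a fixed thickening of $Z$, by a map that kills all higher direct images.

Both $\delta$-functors are therefore effaceable, hence universal. In degree zero, both are right adjoint to $f^*$, so they correspond under $\mathbf C^{-1}$ by (3). Thus they correspond in all degrees. Taking $S$ to be a point gives the comparison of cohomology. ∎

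### 5.3. Bundles and holonomic modules

For $a=(a_j)$ with $a_j\in H^0(X,\operatorname{Sym}^j\Omega^1)$, let $Z_a\subset T^*X$ be the zero scheme of
$$\lambda^r+a_1\lambda^{r-1}+\dots+a_r,$$
viewed as a section of the pullback of $\operatorname{Sym}^r\Omega^1_X$. It is finite over $X$.

The characteristic polynomial of a $p$-curvature is horizontal, so it has the form $F^*a$, as in [LP]. By Cayley–Hamilton, a Higgs bundle or a vector bundle with connection that has invariant $a$ is supported on $Z_a$. The points of $Z_a$ are the joint eigenvalues, so the support equals $Z_a$ as a set.

*Proof of Proposition 1.6.* (1) By (4.1), the characteristic polynomials are specializations of a single $a$ over $\mathbb K$. The scheme $Z_a$ is proper.

(2) We must show that $Z_a$ is isotropic. Put $d=\dim X$ and $p=p_i$, and let $z$ be a generic point of $Z_{a,i}$. It lies over the generic point of $X_i$, because $M_i$ is torsion-free. So the central simple algebra $\mathcal D\otimes k(z)$, of degree $p^d$, has a nonzero module of dimension at most $rp^d$. Its index is then a power of $p$ which is at most $r$, hence equals $1$ once $p>r$. Proposition 4.7 applies.

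(3) The claim is local, since we can take the union of the scheme-theoretic closures of the supports found on a finite cover. So embed $X$ as a closed subvariety of $\mathbb A^n$. The scheme-theoretic support of the direct image of $M_i$ is the preimage of that of $M_i$ under $T^*\mathbb A^n|_X\to T^*X$. Pulling back along a linear section of this map, which respects tautological forms, reduces us to $X=\mathbb A^n$.

Let $e$ be the Bernstein multiplicity of $M$. Bitoun proves that, at closed points of a dense open subset of the base of a spreading out, the reduction of $M$ is a pure module of dimension $n$ and multiplicity $ep^n$ over the center (see the survey in [Bi, §1.1]). This applies to almost all $M_i$.

Every nonzero module over $\mathcal D\otimes k(z)$ has dimension at least $p^n$. So the reduced support of $M_i$ has degree at most $e$, and at each of its generic points $z$ the stalk is killed by $\mathfrak m_z^e$. By purity, the $e$-th power of the radical ideal of the support kills $M_i$.

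The support is cut out as a set by polynomials of degree at most $e$. These generate the specializations of an ideal $\mathfrak a$ over $\mathbb K$. Thus $M_i$ is supported on the specialization of $V(\mathfrak a^e)$. This subscheme is isotropic by the index argument of (2), with $e$ in place of $r$. ∎

*Proof of Corollary 1.7.* We claim that, in all sufficiently large characteristics, every $Z_a$ carries a line bundle $L$ as in Proposition 2.3. Otherwise there is a sequence of counterexamples over countable fields with $p_i\to\infty$. By (4.1), it defines a projective pair and a point $a$ over $\mathbb K$. Since $Z_a$ is proper, Theorem 4.3 gives a contradiction.

Given $L$, the functor of Construction 5.1 is linear over $\mathcal O_{Z_a}$, so it applies to families over any base scheme. By Cayley–Hamilton, families in either Hitchin fiber are supported on $Z_a$. By (5.1), the functor and its inverse preserve local freeness, rank and the characteristic polynomial. So it identifies $h_{\rm Dol}^{-1}(a)$ with $h_{\rm dR}^{-1}(a)$. ∎
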